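# Resolvent, spectral measure and dispersion on flat surfaces with many conical points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zhang computed the resolvent and spectral measure of a flat two-dimensional cone and deduced dispersive estimates. We treat flat surfaces with any number of conical points, in any position. The main estimate says that a wave diffracted $n$ times obeys the bounds of a free wave up to a factor $C^n$, uniformly in all lengths and angles. We deduce the wave dispersive estimate on every bounded time interval. Outside any nontrapping polygonal obstacle we prove the global, lossless Schrödinger and wave dispersive estimates. On every bounded polygon we obtain logarithmic improvements of the eigenfunction bounds and of the two-term Weyl law.

## 1. Introduction

### 1.1. Previous results

**One conical point.** Building on Cheeger–Taylor [CT], Zhang [Z] wrote the resolvent and spectral measure of a flat cone as a geometric term plus a diffractive term. He deduced the half-wave dispersive estimate and reproved Ford's Schrödinger estimate [F]. Later work treats magnetic potentials [GWXZ], Bochner–Riesz means [JZZ] and general cross sections [JZ]. All of it concerns a single tip. With several tips, finite propagation speed transfers the wave estimate only for short times.

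**Several conical points.** The difficulty is *geometric* diffraction, where a ray grazes a tip and the diffraction coefficient is infinite.

- Ford–Hassell–Hillairet [FHH] describe the propagator microlocally along rays with at most two geometric diffractions.
- Baskin–Marzuola–Wunsch [BMW], using [BW], prove Strichartz estimates outside nontrapping polygons with no three vertices collinear along a geometric geodesic. Their estimates are global in time for the Dirichlet condition, and they pose the Neumann case as an open problem.
- Yang–Zhang [YZ] prove Strichartz estimates for several Aharonov–Bohm poles, no three collinear. Neither [BMW] nor [YZ] gives $L^1\to L^\infty$ decay.
- Blair–Ford–Marzuola [BFM] prove spectral cluster bounds on polygons for windows of length one. The two-term Weyl law with remainder $o(\lambda)$ goes back to Ivrii and, for piecewise smooth boundaries, Vassiliev [V].

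The form of the multiple-diffraction series used below is not new. It goes back to Šťovíček [S] for solenoids and to Hannay–Thain [HT] for straight reflectors. As [YZ] remark, it is hard to extract decay from such an infinite sum. What is new here is a uniform estimate of every term, a convergence proof that covers exactly collinear configurations, and the consequences stated below. I know of no earlier proof of these.

### 1.2. Setting

A *flat surface* $X$ is a connected oriented surface without boundary that has a simplicial triangulation by isometrically glued Euclidean triangles. We require side lengths in $[c,C]$, angles at least $c$, and at most $C$ triangles at each vertex.

Let $P$ be the set of vertices of total angle $\beta\ne2\pi$, and let $X^\circ=X\setminus P$. Let $\Delta\ge0$ be the Friedrichs extension of the Laplacian on $C_c^\infty(X^\circ)$. Flat cones and compact oriented Euclidean surfaces with conical singularities are examples.

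A *polygonal domain* $\Omega\subset\mathbb R^2$ is a connected open set, bounded or exterior, lying on one side of finitely many disjoint simple closed polygonal curves. Its double $X$ is a flat surface with a reflection $y\mapsto y^*$. The Dirichlet (upper sign) and Neumann (lower sign) Laplacians satisfy
$$F(\Delta_\Omega)(x,y)=F(\Delta)(x,y)\mp F(\Delta)(x,y^*).\tag{1}$$

A *segment* is a nonconstant, locally straight curve whose interior avoids $P$. A *path* $\gamma$ from $x\in X^\circ$ to $y\in X^\circ$ is a concatenation of $n+1$ segments
$$x=p_0\to p_1\to\dots\to p_n\to y,\qquad p_1,\dots,p_n\in P,\quad n\ge0 .$$
Let $r_0,\dots,r_n$ be their lengths, $L_\gamma=\sum r_j$, and $n_\gamma=n$. Let $\beta_j$ be the cone angle at $p_j$. Let $\theta_j\in\mathbb R/\beta_j\mathbb Z$ be the counterclockwise angle at $p_j$ from the reversed incoming direction to the outgoing direction. We call $\theta_j$ *geometric* if $\theta_j\equiv\pm\pi$.

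Define the even function
$$a^\epsilon_\beta(z)=\frac1{2\beta}\Big[\cot\frac{\pi(z-\pi+\epsilon)}\beta-\cot\frac{\pi(z+\pi-\epsilon)}\beta\Big].$$
For $\kappa>0$ put
$$G_\gamma(\kappa)=\lim_{\epsilon\downarrow0}\frac1{4\pi}\int_{\mathbb R^{n+1}}\prod_{j=0}^ne^{-\kappa r_j\cosh u_j}\prod_{j=1}^na^\epsilon_{\beta_j}\big(\theta_j+i(u_j-u_{j-1})\big)\,du.\tag{2}$$
The limit exists because the first product is a Schwartz function and each $a^\epsilon_\beta(\theta+i\,\cdot)$ converges as a tempered distribution.

For $n=0$, (2) equals $(2\pi)^{-1}K_0(\kappa r_0)$, where $K_m$ denotes the modified Bessel function. For $n=1$ it is, up to normalization, the diffractive term of [Z].

### 1.3. Results

Let $\Sigma=\{\kappa\neq0:|\arg\kappa|<2\pi/3\}$, and fix $\phi\in C_c^\infty((1/2,2))$. Constants may depend on the surface and on $\phi$, but never on $x,y,\gamma,t$ or the frequency.

**Theorem 1.** For every flat surface there are constants $C_0,h\ge1$ with the following properties. All sums run over the paths from $x$ to $y$.

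(a) Each $G_\gamma$ extends holomorphically to $\Sigma$, and $G_\gamma=e^{-\kappa L_\gamma}b_\gamma$ with
$$|\kappa L_\gamma|^{1/2}|b_\gamma(\kappa)|+|\kappa b_\gamma'(\kappa)|\le C_0^{n_\gamma+1}.\tag{3}$$
Moreover,
$$\sum_\gamma C_0^{n_\gamma+1}e^{-hL_\gamma}\le C.\tag{4}$$

(b) For $x\ne y$ and $\operatorname{Re}\kappa>h$,
$$(\Delta+\kappa^2)^{-1}(x,y)=\sum_\gamma G_\gamma(\kappa).$$

(c) For $\lambda>0$ let $e_\gamma(\lambda)=\frac\lambda{\pi i}\big(G_\gamma(-i\lambda)-G_\gamma(i\lambda)\big)$. Then
$$e_\gamma=\lambda\sum_\pm e^{\pm i\lambda L_\gamma}\alpha_\gamma^\pm,\qquad|\partial_\lambda^j\alpha_\gamma^\pm|\le C(j)\,C_0^{n_\gamma}\lambda^{-j}(1+\lambda L_\gamma)^{-1/2}.\tag{5}$$
If $F$ is even and $\hat F\in C_c^\infty((-T,T))$, then for $x\neq y$
$$F(\sqrt\Delta)(x,y)=\sum_{L_\gamma<T}\int_0^\infty F(\lambda)e_\gamma(\lambda)\,d\lambda.\tag{6}$$
For $x=y$, one adds $\frac1{2\pi}\int_0^\infty F(\lambda)\lambda\,d\lambda$ to the right side.

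(d) For all $t\in\mathbb R$ and $\mu\ge1$,
$$\|e^{it\sqrt\Delta}\phi(\sqrt\Delta/\mu)\|_{L^1\to L^\infty}\le Ce^{C|t|}\mu^2(1+\mu|t|)^{-1/2}.$$

On a single cone there are boundedly many paths, all with $n\le1$, and one recovers the results of [Z]. In general some growth in (d) is necessary, since $X$ may be compact. I do not claim that the exponential rate is optimal.

Following [BW, BMW], an exterior polygonal domain is *nontrapping* if the following holds for a disc $B$ containing the obstacle: the paths in the double that lie over $B$ and have only geometric angles have bounded length. The exterior of any convex polygon is an example. We impose no condition on collinear vertices.

**Theorem 2.** Let $\Omega$ be a nontrapping exterior polygonal domain, with Dirichlet or Neumann condition. For a.e. $(x,y)$ and all $\lambda>0$, the spectral measure of $\sqrt{\Delta_\Omega}$ has the form
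$$\frac{dE}{d\lambda}(\lambda;x,y)=\lambda\sum_ke^{i\lambda d_k}\alpha_k(\lambda),\qquad|\partial_\lambda^j\alpha_k|\le C(j)\,w_k\lambda^{-j}(1+\lambda|d_k|)^{-1/2},\tag{7}$$
where $d_k\in\mathbb R$ and $\sum_kw_k\le C$. For all $t\ne0$ and all $\mu>0$,
$$\|e^{-it\Delta_\Omega}\|_{L^1\to L^\infty}\le\frac C{|t|},\qquad\|e^{it\sqrt{\Delta_\Omega}}\phi(\sqrt{\Delta_\Omega}/\mu)\|_{L^1\to L^\infty}\le\frac{C\mu^2}{(1+\mu|t|)^{1/2}}.$$

By [KT], the global Schrödinger Strichartz estimates follow for both boundary conditions.

**Theorem 3.** On every flat surface, and on every polygonal domain with either boundary condition,
$$\|\mathbf 1_{[\lambda,\lambda+1/\log\lambda]}(\sqrt\Delta)\|_{L^2\to L^p}\le C_p\frac{\lambda^{1/2-2/p}}{\sqrt{\log\lambda}},\qquad 6<p\le\infty,\quad\lambda\ge2.\tag{8}$$
Let $N(\lambda)$ count the eigenvalues of $\sqrt\Delta$ up to $\lambda$. For compact $X$ and bounded $\Omega$,
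$$N_X(\lambda)=\frac{|X|}{4\pi}\lambda^2+O\Big(\frac\lambda{\log\lambda}\Big),\qquad N_\Omega(\lambda)=\frac{|\Omega|}{4\pi}\lambda^2\mp\frac{|\partial\Omega|}{4\pi}\lambda+O\Big(\frac\lambda{\log\lambda}\Big).$$

Apart from textbook analysis, the proofs use two standard results.

**(A)** If $\Gamma\subset\mathbb C$ is a Lipschitz graph over $\mathbb R$, the operators $f\mapsto\int_\Gamma f(v)(u-v-i\varphi)^{-1}dv$ are bounded on $L^2(\Gamma)$, uniformly in real $\varphi\ne0$. This is the boundedness of the Cauchy integral [CMM] and of its nontangential maximal function.

**(B)** On a connected Lipschitz exterior domain, the cut-off Dirichlet or Neumann resolvent $(\Delta_\Omega+\kappa^2)^{-1}$ continues holomorphically across $i\mathbb R\setminus\{0\}$, as a map from the dual of the form domain to the form domain. This is meromorphic continuation together with Rellich's theorem [DZ, Chapter 4].

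## 2. The uniform estimate: proof of Theorem 1(a)

### 2.1. A common contour

Let $\Gamma$ be the curve $u(\tau)=2\operatorname{arsinh}(e^{-i\pi/8}\tau)$, $\tau\in\mathbb R$. On it,
$$\cosh u-1=2e^{-i\pi/4}\tau^2,\qquad u'(\tau)=2e^{-i\pi/8}(1+e^{-i\pi/4}\tau^2)^{-1/2}.$$
Thus $\Gamma$ is a graph of slope at most $\tan(\pi/8)$ in absolute value. It lies in $|\operatorname{Im}u|\le\pi/4$, and $|du|\asymp d\tau/\langle\tau\rangle$, where $\langle\tau\rangle=(1+\tau^2)^{1/2}$.

For small $\epsilon>0$, the poles of $w\mapsto a^\epsilon_{\beta_j}(\theta_j+iw)$ are nonzero and purely imaginary. The difference of two points on one graph is never such a number. We may therefore move all the variables in (2) *simultaneously* from $\mathbb R$ to $\Gamma$, through the graphs $\{\operatorname{Re}u+is\operatorname{Im}u:u\in\Gamma\}$, $0\le s\le1$. The integrand decays superexponentially throughout, so Stokes' theorem applies.

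Before taking the limit in $\epsilon$, we obtain
$$b^\epsilon_\gamma(\kappa)=\frac1{4\pi}\int_{\Gamma^{n+1}}\prod_{j=0}^n\Phi_j(u_j)\prod_{j=1}^na^\epsilon_{\beta_j}(\theta_j+i(u_j-u_{j-1}))\,du,\tag{9}$$
where $\Phi_j=e^{-z_j\tau^2}$ and $z_j=2e^{-i\pi/4}\kappa r_j$.

This is holomorphic for $-\pi/4<\arg\kappa<3\pi/4$. It is real for $\kappa>0$, as the substitution $u\mapsto-u$ in (2) shows. By reflection it suffices to consider $0\le\arg\kappa\le2\pi/3$, where $\operatorname{Re}z_j\ge c|z_j|$.

### 2.2. A submultiplicative size

Near geometric angles the kernels in (9) are not uniformly integrable. We treat them as singular integrals.

For a function $f$ on $\Gamma$, write $f'=df/du$. Let $\|f\|_*$ be the supremum of $\|f\|_{L^2(I)}$ over arcs $I$ of length one. Put
$$\|f\|_{(\Lambda)}=\Lambda^{1/2}\|f\|_*+\Lambda^{-1/2}\|f'\|_*,\qquad[f]=\inf_{\Lambda\ge1}\|f\|_{(\Lambda)}.$$
Define
$$A_jf(u)=\int_\Gamma a^\epsilon_{\beta_j}(\theta_j+i(u-v))f(v)\,dv.$$
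The transpose $A_j^t$ has the same form, with angle $-\theta_j$.

**Lemma 4.** Let $f,g$ be bounded $C^1$ functions with bounded derivatives. Uniformly in the angles, the lengths, $\kappa$ and $\epsilon$:

1. $\|f\|_\infty\le[f]$ and $[fg]\le2[f][g]$.
2. $[A_jf]\le C[f]$.
3. $[\Phi_j]\le C$, $\ \|\Phi_j\|_{L^1}\le C|\kappa r_j|^{-1/2}$, and $\|\kappa\partial_\kappa\Phi_j\|_{L^1}\le C$.
4. If $\theta_j$ is at distance at least $\eta>2\epsilon$ from the geometric angles, then $[A_jf]\le C_\eta\|f\|_{L^1}$.

*Proof.* (1) We have $\|f\|_\infty^2\le\|f\|_*^2+2\|f\|_*\|f'\|_*\le\|f\|_{(\Lambda)}^2$. If $\Lambda\ge\Lambda'$, the Leibniz rule gives
$$\|fg\|_{(\Lambda)}\le\|f\|_{(\Lambda)}\|g\|_\infty+\|f\|_\infty\Lambda^{-1/2}\|g'\|_*\le2\|f\|_{(\Lambda)}\|g\|_{(\Lambda')}.$$
If $\Lambda<\Lambda'$, exchange $f$ and $g$. Now take infima.

(2) The cone angles lie in a compact subset of $(0,\infty)$. Write $w=u-v$, so that $|\operatorname{Im}w|\le\pi/2$.

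For $|\operatorname{Re}w|\ge1$ the kernel is $O(e^{-c|\operatorname{Re}w|})$, because the two cotangents have the same limits at infinity. For $|\operatorname{Re}w|\le2$ it is a bounded function plus boundedly many terms $\pm(2\pi i(w-i\varphi))^{-1}$, with $\varphi\ne0$ real.

Given a unit arc, split $f$ into its part within horizontal distance one of the arc and the rest. Apply (A) to the first part and the exponential decay to the second. This gives $\|A_jf\|_*\le C\|f\|_*$. Integration by parts gives $(A_jf)'=A_j(f')$, and (2) follows.

(3) Write $z=z_j$. Then
$$|\Phi_j|\le e^{-c|z|\tau^2},\qquad|\Phi_j'|\le C|z||\tau|\langle\tau\rangle e^{-c|z|\tau^2}.$$
If $|z|\le1$, both are bounded, and we take $\Lambda=1$. If $|z|\ge1$, take $\Lambda=|z|^{1/2}$. Then $\|\Phi_j\|_{L^2}^2\le C/\Lambda$ and $\|\Phi_j'\|_{L^2}^2\le C\Lambda$.

The two $L^1$ norms are at most $C\int e^{-c|z|\tau^2}d\tau$ and $C\int|z||\tau|e^{-c|z|\tau^2}d\tau$ respectively.

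(4) The differences $u-v$ lie in $|\operatorname{Im}w|\le\tan(\pi/8)|\operatorname{Re}w|$, hence at distance at least $c\eta$ from the poles. So the kernel and its derivative are bounded by $C_\eta$. ∎

*Proof of (3).* For any index $k$, integrate (9) from both ends towards $u_k$:
$$b_\gamma^\epsilon=\frac1{4\pi}\int_\Gamma\Phi_k\cdot\big(A_k\Phi_{k-1}\cdots A_1\Phi_0\big)\cdot\big(A_{k+1}^t\Phi_{k+1}\cdots A_n^t\Phi_n\big)\,du.\tag{10}$$
Each operator acts on everything to its right within its bracket, and an empty bracket equals $1$. By Lemma 4, the product of the two brackets is bounded pointwise by $C^n$.

Choose $k$ with $r_k\ge L_\gamma/(n+1)$. Then $|b^\epsilon_\gamma|\le C^{n+1}|\kappa L_\gamma|^{-1/2}$.

The derivative $\kappa\partial_\kappa b_\gamma^\epsilon$ is the sum over $k$ of (10) with $\Phi_k$ replaced by $\kappa\partial_\kappa\Phi_k$. It is therefore at most $(n+1)C^{n+1}$. Vitali's theorem lets $\epsilon\downarrow0$, which proves (3). ∎

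We also need a refinement. For $2\le j\le n-1$, both segments adjacent to $p_j$ join cone points, so they have length at least $c$. Using part 4 of the lemma in place of part 2 at such indices gives the following.

**Lemma 5.** Suppose that $m$ of the angles $\theta_2,\dots,\theta_{n-1}$ are at distance at least $\eta$ from the geometric angles. Then the right side of (3) may be multiplied by $(C_\eta|\kappa|^{-1/2})^m$.

### 2.3. Counting paths

Every ball of a small fixed radius lies in the star of a vertex. Inside a star, a straight piece either meets the centre or subtends an angle less than $\pi$ there. So a segment of length at most $r$ is covered by a chain of at most $C(1+r)$ triangles, with consecutive triangles sharing a side, whose unfolding in the plane straightens the segment.

The chain and the endpoints determine the segment. Hence two given points are joined by at most $Ce^{Cr}$ segments of length at most $r$. Also, a ball of radius $r$ meets at most $Ce^{Cr}$ triangles.

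For large $h$, the sum of $e^{-h\cdot\text{length}}$ is therefore uniformly bounded over the segments joining two given points, and over those joining a given point to $P$. Segments from a given cone point to $P$ have length at least $c$, so for them the sum is at most $1/(2C_0)$ once $h$ is large enough. Summing a geometric series in $n$ proves (4). In particular,
$$\sum_{L_\gamma\le T}C_0^{n_\gamma}\le Ce^{hT}.\tag{11}$$

## 3. The resolvent: proof of Theorem 1(b)

Fix $x$ and let $U(\kappa,y)=\sum_\gamma G_\gamma(\kappa)$. By (3) and (4), the series converges for $\operatorname{Re}\kappa>h$, and
$$|U(\kappa,y)|\le Cd(x,y)^{-1/2}e^{-(\operatorname{Re}\kappa-h)d(x,y)}.\tag{12}$$
Paths appear and disappear as $y$ moves. We group them into smooth solutions of the Helmholtz equation.

**Step 1: a shift identity.** Let $\kappa>0$. Let $\mathcal A_\theta$ be convolution on $\mathbb R$ with $\lim_{\epsilon\downarrow0}a_\beta^\epsilon(\theta+i\,\cdot)$. Suppose $f$ is holomorphic in $|\operatorname{Im}u|<\pi/2$ and rapidly decreasing on closed substrips. Then $\mathcal A_\theta f$ is holomorphic there and bounded on closed substrips.

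For real $\varphi$ that is small in terms of $\theta$ and $\beta$ only, we claim
$$(\mathcal A_{\theta+\varphi}f)(u)=(\mathcal A_\theta f-\iota f)(u-i\varphi).\tag{13}$$
Here $\iota=1$ if $\theta\equiv\pi$ and $\varphi<0$, or if $\theta\equiv-\pi$ and $\varphi>0$. Otherwise $\iota=0$.

Indeed, for $0<\epsilon<|\varphi|$ the regularized left side is
$$\int_{\mathbb R-i\varphi}a^\epsilon_\beta(\theta+is)f(u-i\varphi-s)\,ds.$$
Move the contour to $\mathbb R$. In the first case we cross the pole $s=i\epsilon$, where the kernel has residue $1/(2\pi i)$. In the second we cross $s=-i\epsilon$, with residue $-1/(2\pi i)$, in the opposite direction. In both cases the contribution tends to $-f(u-i\varphi)$. Otherwise no pole is crossed. This proves (13).

**Step 2: telescoping.** Let $\gamma$ be a path from $x$ to $y_0\in X^\circ$. Take positively oriented Euclidean coordinates $y=(\xi_1,\xi_2)$ centred at $y_0$, with $\gamma$ arriving in the positive $\xi_1$ direction. Define $m\in\{0,\dots,n\}$ as follows:

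- if $\xi_2<0$, it is the largest number such that the last $m$ angles are all $\equiv\pi$;
- if $\xi_2>0$, it is the largest number such that the last $m$ angles are all $\equiv-\pi$;
- if $\xi_2=0$, it is $0$.

On the side of $y$, the last $m+1$ segments unfold onto the $\xi_1$ axis. So for $y$ near $y_0$ and $n-m\le k\le n$, there is a path $\gamma_k(y)$ that follows $\gamma$ to $p_k$ and then goes straight to $y$. Its last segment has vector
$$(\xi_1+r_k+\dots+r_n,\ \xi_2)=\rho(\cos\varphi,\sin\varphi),$$
and its last angle, if $k\ge1$, is $\theta_k+\varphi$.

Set $H_0=1$ and $H_k=\mathcal A_{\theta_k}(e^{-\kappa r_{k-1}\cosh}H_{k-1})$. Define
$$S_k(y)=\frac1{4\pi}\int_{\mathbb R}e^{-\kappa[(\xi_1+r_k+\dots+r_n)\cosh u+i\xi_2\sinh u]}H_k(u)\,du.$$
The square bracket equals $\rho\cosh(u+i\varphi)$. Applying (13) and shifting $u$ by $i\varphi$ gives
$$G_{\gamma_k(y)}=S_k-S_{k-1}\quad(n-m<k\le n),\qquad G_{\gamma_{n-m}(y)}=S_{n-m}.$$
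Thus $\sum_kG_{\gamma_k(y)}=S_n(y)$, whatever the sign of $\xi_2$. The function $S^\gamma:=S_n$ is smooth near $y_0$. It satisfies $(\Delta+\kappa^2)S^\gamma=0$, because $\cosh^2-\sinh^2=1$.

**Step 3: the groups exhaust the paths.** Fix $T\ge1$, and consider the finitely many paths $\gamma$ to $y_0$ with $L_\gamma\le T+1$. For $y$ near $y_0$ the paths $\gamma_k(y)$ are distinct: they converge to $\gamma$ as $y\to y_0$, and $k$ is their number of vertices.

We claim that, for $y$ near $y_0$, they include every path to $y$ of length at most $T$, except the short segment from $x$ to $y$ when $y_0=x$.

To see this, take paths of length at most $T$ ending at points $y_i\to y_0$. Pass to a subsequence along which:

- they agree up to their last vertex, which is possible by §2.3;
- their last segments converge;
- the initial directions of those segments are constant or converge strictly from one side.

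If the limit of the last segments is a point, we are in the exceptional case. Otherwise the limit is a path $\gamma$ to $y_0$. The last segments issue from one point and approach their limit from one side, so they pass every cone point on the limit on that same side. They are therefore the last segments of the paths $\gamma_k(y_i)$, for some $k$ and all large $i$. This proves the claim.

Consequently, on a neighbourhood of $y_0$ independent of $\kappa>h$,
$$U=\mathbf 1_{\{y_0=x\}}\frac{K_0(\kappa d(x,y))}{2\pi}+\sum_{L_\gamma\le T+1}S^\gamma(y)+O(e^{-(\kappa-h)T}).\tag{14}$$
The error is a sum over paths longer than $T$, and is bounded using (3) and (4).

Since $T$ is arbitrary, $U$ is continuous for $y\ne x$. Likewise, as $y\to x$, the difference $U-K_0(\kappa d(x,y))/(2\pi)$ tends to the sum over paths from $x$ to $x$. By Vitali's theorem, both statements extend to $\operatorname{Re}\kappa>h$.

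**Step 4: the equation.** For $f\in C_c^\infty(X^\circ)$ let
$$W(\kappa)=\int U(\kappa,y)(\Delta+\kappa^2)f(y)\,dy-f(x).$$
By (12), $W/\kappa^2$ is bounded and holomorphic for $\operatorname{Re}\kappa>h$. By (14) and a partition of unity, it is $O_T(e^{-\kappa T})$ on the real axis, for every $T$. The Phragmén–Lindelöf principle forces $W=0$. So $(\Delta+\kappa^2)U=\delta_x$ on $X^\circ$.

**Step 5: the domain.** Let $\kappa$ be large and real. By (12) and §2.3, $U\in L^2(X)$ uniformly in $x$. Subtract from $U$ a cut-off copy of $K_0/(2\pi)$ near $x$, and call the result $v$. Then $v\in L^2$, it is locally bounded on $X$, and $g=(\Delta+\kappa^2)v\in C_c^\infty(X^\circ)$.

Choose Lipschitz cutoffs $0\le\psi_i\le1$, compactly supported in $X^\circ$, with $\psi_i\to1$ and $\int|\nabla\psi_i|^2|v|^2\to0$. Logarithmic cutoffs at the cone points and slowly varying cutoffs at infinity achieve this. The identity
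$$\int|\nabla(\psi_iv)|^2+\kappa^2|\psi_iv|^2=\operatorname{Re}\int\psi_i^2g\bar v+\int|\nabla\psi_i|^2|v|^2$$
shows that $\psi_iv$ is bounded in the form domain. So $v$ lies in the form domain, and hence in the Friedrichs domain.

Pairing $(\Delta+\kappa^2)U=\delta_x$ with $(\Delta+\kappa^2)^{-1}f$ now gives $(\Delta+\kappa^2)^{-1}f(x)=\int Uf$. Analytic continuation in $\kappa$ proves (b). ∎

We have also shown that, for a fixed large $\kappa_*$,
$$R_*=(\Delta+\kappa_*^2)^{-1}\ \text{ is bounded } L^2\to L^\infty\text{ and }L^1\to L^2.\tag{15}$$
By (1), the same holds on polygonal domains.

## 4. Proof of Theorem 1(c) and (d)

Let $D=\{\lambda_-<|\kappa|<\lambda_+,\ |\arg\kappa|<\pi/2+\eta\}$, where $0\le\lambda_-<\lambda_+\le\infty$ and $\eta>0$. We call $g=e^{-\kappa L}b$ a *wave of length $L\ge0$ and size $w$* on $D$ if $b$ is holomorphic there and
$$|\kappa L|^{1/2}|b|+|\kappa b'|\le w.$$

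**Lemma 6.** For such $g$ and $2\lambda_-<\lambda<\lambda_+/2$,
$$g(-i\lambda)-g(i\lambda)=\sum_\pm e^{\pm i\lambda L}\alpha^\pm(\lambda),\qquad|\partial^j_\lambda\alpha^\pm|\le C_{j,\eta}\,w\lambda^{-j}(1+\lambda L)^{-1/2}.$$

*Proof.* Where $\lambda L\ge1$, take $\alpha^\pm=\pm b(\mp i\lambda)$ and use Cauchy's estimates on discs of radius $c\lambda$.

Where $|\kappa|L\le4$, we have $|\kappa g'|\le Cw$. Integrating along a half circle shows that $g(-i\lambda)-g(i\lambda)=O(w)$, also for complex $\lambda$ with $|\arg\lambda|<\eta$. For $\lambda L\le2$, take $\alpha^+$ to be $e^{-i\lambda L}$ times this difference, take $\alpha^-=0$, and use Cauchy's estimates again.

Join the two choices with a smooth cutoff in $\lambda L$. ∎

Together with (3), this proves (5).

For $F$ as in (c), the residue theorem and the spectral theorem give
$$F(\sqrt\Delta)=\frac1{\pi i}\int_{\operatorname{Im}\lambda=h+1}F(\lambda)\lambda(\Delta-\lambda^2)^{-1}d\lambda.$$
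Insert the series from (b), with $\kappa=-i\lambda$. We have $|F(\lambda)|\le C_N\langle|\lambda|\rangle^{-N}e^{T|\operatorname{Im}\lambda|}$. If $L_\gamma\ge T$, move the contour upwards to infinity; by (3), the term vanishes. For the remaining terms, move the contour to $\mathbb R$ and use that $F$ is even. This proves (6). The diagonal case follows from the limit noted after (14) and dominated convergence.

For (d), suppose $|\partial^j\alpha|\le w\lambda^{-j}(1+\lambda|d|)^{-1/2}$ for $j=0,1$. The trivial bound and one integration by parts give
$$\Big|\int e^{i\lambda(t+d)}\phi(\lambda/\mu)\lambda\alpha(\lambda)\,d\lambda\Big|\le\frac{Cw\mu^2}{(1+\mu|d|)^{1/2}(1+\mu|t+d|)}\le\frac{Cw\mu^2}{(1+\mu|t|)^{1/2}}.\tag{16}$$

Let $F(\lambda)=e^{it|\lambda|}\phi(|\lambda|/\mu)$, so that $\hat F(s)=\mu\sum_\pm\hat\phi(\mu(\pm s-t))$. Write $F=F_1+F_2$, where $\hat F_1$ is $\hat F$ times an even cutoff equal to one for $|s|\le|t|+1$ and supported in $|s|<|t|+2$.

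Since $\mu\ge1$, every derivative of $\hat F_2$ is uniformly bounded in $L^1$. Hence $|F_2|\le C\langle\lambda\rangle^{-4}$. By (15), $F_2(\sqrt\Delta)$ has a bounded kernel, and by (5), $\int F_2e_\gamma=O(C_0^{n_\gamma})$.

Apply (6) to $F_1=F-F_2$, and use (11) and (16). The kernel of $F(\sqrt\Delta)$ is at most
$$Ce^{h|t|}\big(\mu^2(1+\mu|t|)^{-1/2}+1\big).$$
This proves (d). ∎

## 5. Exterior domains: proof of Theorem 2

By scaling, assume that the obstacle lies in the disc $B_{1/2}$. Write $R=(\Delta_\Omega+\kappa^2)^{-1}$, with kernel $G$. We show that $G$ is a sum of waves of bounded total size, first at high frequency and then at bounded frequency.

### 5.1. High frequencies

A segment in the double projects to a billiard trajectory. Its part over $B_1$ is connected and, by nontrapping, has bounded length. So it has boundedly many reflections. By unfolding, it is determined by its endpoints and the sequence of sides it hits.

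Any two points are therefore joined by boundedly many segments. Since $P$ is finite, there are at most $M^{n+1}$ paths from $x$ to $y$ with $n$ vertices, for some constant $M$.

The angles $\theta_2,\dots,\theta_{n-1}$ belong to a fixed finite set. Those that are not geometric are thus at distance at least some $\eta>0$ from the geometric angles. By nontrapping, there is $m_0$ such that any $m_0$ consecutive ones include a nongeometric angle.

Choose $\lambda_0$ large. By Lemma 5, on $\Sigma\cap\{|\kappa|>\lambda_0\}$ the function $G_\gamma$ is a wave of size
$$w_\gamma=C_0^{n+1}\big(C_\eta\lambda_0^{-1/2}\big)^{\lfloor(n-2)_+/m_0\rfloor},\qquad\text{and}\qquad\sum_\gamma w_\gamma\le C.$$
The series in Theorem 1(b) therefore converges uniformly for $\operatorname{Re}\kappa\ge0$, $|\kappa|>\lambda_0$. By analytic continuation it represents the resolvent there, including its boundary values on the spectrum. Formula (1) transfers this to $\Omega$.

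### 5.2. The cut-off resolvent at bounded frequencies

Let $D=\{0<|\kappa|<16\lambda_0,\ |\arg\kappa|<\pi/2+\eta'\}$ with $\eta'>0$ small, and put $\ell=\log(2+1/|\kappa|)$. For a holomorphic function $f$ on $D$ with values in a Banach space, write $f\in\mathcal S^m$ if
$$\|f\|+\ell\,\|\kappa f'\|\le C\ell^m.$$
Orders add under products. By Cauchy's estimates, a function that is $O(|\kappa|^a)$, with $a>0$, on a slightly larger region belongs to $\mathcal S^{-1}$.

Let $\Omega_4=\Omega\cap B_4$ and $V=H^1(\Omega_4)$, with zero trace on $\partial\Omega$ in the Dirichlet case. Fix $\chi\in C_c^\infty(B_1)$ equal to one on $B_{3/4}$, and put $\psi=1-\chi$.

**Lemma 7.** As a map $V^*\to V$, $R$ belongs to $\mathcal S^1$. Moreover, $\psi+R\Delta\chi$ is a constant function plus a $V$-valued element of $\mathcal S^{-1}$.

*Proof.* By (B), only small $|\kappa|$ needs attention. Let $u_m$ denote the Fourier coefficients of $u$ on $\partial B_4$, and let $\zeta=4\kappa$. Separation of variables outside $B_4$ shows that $R$ is the inverse of the bilinear form
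$$q_\kappa(u,v)=\int_{\Omega_4}(\nabla u\cdot\nabla v+\kappa^2uv)+2\pi\sum_m\Lambda_{|m|}u_mv_{-m},\qquad\Lambda_m=-\frac{\zeta K_m'(\zeta)}{K_m(\zeta)}.$$

For $m\ge1$ we have $\Lambda_m=m+\zeta t_m$, where $t_m=K_{m-1}/K_m$ satisfies $t_{m+1}=(t_m+2m/\zeta)^{-1}$. For small $\zeta$ with $|\arg\zeta|<3\pi/4$ we have $|t_1|\le1$, and induction gives $|t_m|\le1$ for all $m$. Also $\Lambda_0=\zeta K_1/K_0=1/K_0+O(|\zeta|)$. Hence
$$q_\kappa=q_0+\varepsilon\,u_0v_0+O(|\kappa|),\qquad\varepsilon=\frac{2\pi}{K_0(4\kappa)},$$
where
$$q_0(u,v)=\int_{\Omega_4}\nabla u\cdot\nabla v+2\pi\sum_m|m|u_mv_{-m}.$$
Near zero, $\varepsilon\in\mathcal S^{-1}$ and $\varepsilon^{-1}\in\mathcal S^1$.

In the Dirichlet case $q_0$ is coercive, so $R\in q_0^{-1}+\mathcal S^{-1}$. Since $q_0(\psi,v)=-\int v\,\Delta\chi$, we get $\psi+R\Delta\chi\in\mathcal S^{-1}$.

In the Neumann case, $q_0+\varepsilon u_0v_0$ is block diagonal on $V=\mathbb C1\oplus\{u_0=0\}$. The first block is $\varepsilon$. The second is coercive and independent of $\kappa$. A Neumann series gives
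$$R=\varepsilon^{-1}\,1\otimes1+(\text{a fixed operator})+O(|\kappa|\ell^2)\in\mathcal S^1.$$
Finally, $R\Delta\chi=\chi-\kappa^2R\chi$, so $\psi+R\Delta\chi\in1+\mathcal S^{-1}$. ∎

### 5.3. The kernel at bounded frequencies

We show that $G(\kappa;x,y)$ is a sum of at most two waves of bounded size on $D$.

**Both points in $B_2$.** Take $\chi_1\in C_c^\infty(B_4)$ equal to one on $B_3$. Put
$$Z=[\Delta,\chi_1]+(\kappa_*^2-\kappa^2)\chi_1:V\to L^2.$$
Then $\chi_1R=R_*(\chi_1+ZR)$. Combining this with its transpose gives
$$\chi_1R\chi_1=R_*\chi_1^2+R_*Z\chi_1R_*+R_*ZRZ^tR_*.$$
The first two terms depend on $\kappa$ only through $-\kappa^2R_*\chi_1^2R_*$. By (15) and Lemma 7, $|\kappa\partial_\kappa G|\le C$. So $G$ is a wave of length zero.

The identity for $\chi_1R$ also gives
$$\chi_1R\in\mathcal S^1\big(L^2(\Omega_4)\to L^\infty\big),\qquad\chi_1R\Delta\chi\in\mathcal S^0(L^\infty).\tag{17}$$

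**Preparation for $|y|\ge2$.** Let $g_y=(2\pi)^{-1}K_0(\kappa|\cdot-y|)$ and $Q=[\Delta,\chi]$, so that $Q1=\Delta\chi$. Since $(\Delta+\kappa^2)(\psi g_y)=\delta_y-Qg_y$,
$$G(\cdot,y)=\psi g_y+RQg_y.\tag{18}$$
At the point $x$, the first term is a wave of length $|x-y|$, by (3) with $n=0$.

On $B_1$ write $g_y=e^{-\kappa|y|}(k_y+f_y)$, where $k_y$ is constant in space and $f_y(0)=0$. Uniformly in $y$,
$$k_y\in\mathcal S^1,\qquad|k_y|\le C|\kappa y|^{-1/2},\qquad|y|^{1/2}f_y\in\mathcal S^0(C^1(\overline{B_1})).\tag{19}$$
The first two statements follow from (3) with $n=0$, by integrating $|\kappa k_y'|\le C$. For the third, put $\rho=|\cdot-y|$ and use $\zeta e^\zeta K_1(\zeta)=1+O(|\zeta|^{1/2})$. This gives
$$\nabla f_y=-\frac{\nabla\rho}{2\pi\rho}\,e^{\kappa(|y|-\rho)}\,\kappa\rho\, e^{\kappa\rho}K_1(\kappa\rho)=-\frac{\nabla\rho}{2\pi\rho}+O(|\kappa|^{1/2}|y|^{-1/2}).$$

**The case $|x|<2\le|y|$.** The last term of (18) is $e^{-\kappa|y|}b$, where
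$$b=k_y(R\Delta\chi)(x)+(RQf_y)(x).$$
By (17) and (19), $b\in\mathcal S^1$, so $|\kappa b'|\le C$. Also
$$|b|\le C(|k_y|+\ell|y|^{-1/2})\le C|\kappa y|^{-1/2}.\tag{20}$$
So this term is a wave of length $|y|$. The case $|y|<2\le|x|$ is symmetric.

**The case $|x|,|y|\ge2$.** By symmetry assume $|x|\le|y|$. Applying (18) again gives $(RQg_y)(x)=\mathcal T(g_x,g_y)$, where
$$\mathcal T(f,g)=\int(\psi f+RQf)\,Qg.$$
By Lemma 7 and the symmetry of $R$, as a form on $C^1(\overline{B_1})$ we have
$$\mathcal T\in\mathcal S^1,\qquad\mathcal T(1,\cdot),\ \mathcal T(\cdot,1)\in\mathcal S^0,\qquad\mathcal T(1,1)\in\mathcal S^{-1}.$$
The last statement uses $\int\Delta\chi=0$. Therefore $\mathcal T(g_x,g_y)=e^{-\kappa(|x|+|y|)}b$, where
$$b=k_xk_y\mathcal T(1,1)+k_x\mathcal T(1,f_y)+k_y\mathcal T(f_x,1)+\mathcal T(f_x,f_y).$$
Every term belongs to $\mathcal S^1$ and satisfies (20). So this is a wave of length $|x|+|y|$.

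### 5.4. Conclusion

Zero is not an eigenvalue, since constants are not in $L^2(\Omega)$. Stone's formula gives
$$\frac{dE}{d\lambda}=\frac\lambda{\pi i}\big(G(-i\lambda)-G(i\lambda)\big).$$
Apply Lemma 6 to the waves of §5.1 and §5.3, and join the two ranges with a cutoff at $\lambda\approx4\lambda_0$. This proves (7). The wave estimate follows from (16).

For the Schrödinger estimate, choose $\phi$ with $\sum_{\mu\in2^{\mathbb Z}}\phi(\lambda/\mu)=1$. For one term of (7), let
$$I_\mu=\int e^{i(\lambda d-t\lambda^2)}\phi(\lambda/\mu)\lambda\alpha(\lambda)\,d\lambda.$$

If $|d|\notin[\mu|t|/2,\,8\mu|t|]$, the derivative of the phase has modulus at least $\mu|t|/2$. The trivial bound and two integrations by parts give $|I_\mu|\le Cw\mu^2(1+|t|\mu^2)^{-2}$. These bounds sum to $Cw/|t|$.

At most five values of $\mu$ remain. For them, van der Corput's lemma gives
$$|I_\mu|\le Cw|t|^{-1/2}\mu(\mu|d|)^{-1/2}\le Cw/|t|.$$
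Summing over the terms of (7) proves Theorem 2. ∎

## 6. Proof of Theorem 3

We use Theorem 1 up to a logarithmic time, following the strategy of Bérard [B] and Hassell–Tacy [HTa].

Fix an even Schwartz function $\rho\ge0$, positive on $[-1,1]$, with $\int\rho=1$ and $\operatorname{supp}\hat\rho\subset(-1,1)$. Let $T=c_1\log\lambda$ with $c_1>0$ small. By (15), we may assume that $\lambda$ is large.

### 6.1. Spectral clusters

A dyadic partition of the Fourier transform gives $\rho(T\cdot)=\sum_\tau g_\tau$, where $\tau=2^j/\lambda\le2T$ and $j\ge0$. Here $\hat g_\tau$ is supported in $|t|<2\tau$, and
$$|g_\tau(\nu)|\le C_N\,\tau T^{-1}(1+\tau|\nu|)^{-N}.$$
For $j\ge1$, $\hat g_\tau$ vanishes on $|t|\le\tau/2$. In that case $g_\tau$ has a primitive bounded by $C_NT^{-1}(1+\tau|\nu|)^{-N}$.

Put $F_\tau(\nu)=\sum_\pm g_\tau(\pm\nu-\lambda)$. By (5),
$$|e_\gamma(\nu)|\le CC_0^{n_\gamma}\nu,\qquad|e_\gamma'(\nu)|\le CC_0^{n_\gamma}(1+\nu L_\gamma)^{1/2}.$$
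Apply (6) and (11), in which only $L_\gamma<2\tau$ occurs, and integrate by parts once when $j\ge1$. This gives the first of the two bounds
$$\|F_\tau(\sqrt\Delta)\|_{1\to\infty}\le CT^{-1}e^{2h\tau}(\lambda/\tau)^{1/2},\qquad\|F_\tau(\sqrt\Delta)\|_{2\to2}\le C\tau/T.$$
The second follows from the spectral theorem. By interpolation,
$$\|F_\tau(\sqrt\Delta)\|_{p'\to p}\le CT^{-1}\lambda^{1-4/p}\,e^{2h\tau}(\lambda\tau)^{3/p-1/2}.$$

For $p>6$, choose $c_1$ with $4hc_1<1/2-3/p$. Summing separately over $\tau\le1$ and $\tau>1$ gives a total of at most $CT^{-1}\lambda^{1-4/p}$.

The function $\sum_\tau F_\tau$ is nonnegative and bounded below on $[\lambda,\lambda+1/T]$. The $TT^*$ argument now proves (8) on $X$, and (1) gives it on $\Omega$.

### 6.2. The Weyl law

Let $F=\mathbf 1_{[-\lambda,\lambda]}*T\rho(T\cdot)$. For $\nu\ge0$,
$$|F(\nu)-\mathbf 1_{[0,\lambda]}(\nu)|\le C_N(1+T|\nu-\lambda|)^{-N}.$$
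By (8) with $p=\infty$, the interval $[\nu,\nu+1/\log\nu]$ contains $O(\nu/\log\nu)$ eigenvalues. Hence
$$N(\lambda)=\operatorname{Tr}F(\sqrt\Delta)+O(\lambda/T).$$

The additional diagonal term in (6) equals $\lambda^2/(4\pi)+O(\lambda/T)$.

By (5) and one integration by parts, $|\int_0^\nu e_\gamma|\le CC_0^{n_\gamma}\nu^{1/2}L_\gamma^{-3/2}$. Integrating this against $F'$ gives
$$\Big|\int_0^\infty Fe_\gamma\Big|\le CC_0^{n_\gamma}\lambda^{1/2}L_\gamma^{-3/2}.\tag{21}$$

Let $\delta(x)=\min(1,d(x,P))$. The ball of radius $c\delta(x)$ about $x$ is a Euclidean disc, so every path from $x$ to itself has length at least $c\delta(x)$. Since $\delta^{-3/2}$ is integrable, (11) and (21) show that these paths contribute $O(e^{hT}\lambda^{1/2})$ to the trace. This is $O(\lambda^{3/4})$ for small $c_1$, which proves the formula for $N_X$.

For $\Omega$, by (1) it remains to compute $\int_\Omega F(\sqrt\Delta)(x,x^*)\,dx$. Consider the collar of points at normal distance $0<d<c'\delta(s)$ from a boundary point $s$, with $c'$ small.

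For $x$ in the collar, one path from $x$ to $x^*$ is the perpendicular segment of length $2d$. It lies in the Euclidean disc about $x$, so all other paths have length at least $c\delta(x)$. For $x$ outside the collar, $d(x,\partial\Omega)\ge c''\delta(x)$, so every path to $x^*$ has length at least $c''\delta(x)$. As before, all paths except the perpendicular segments contribute $O(\lambda^{3/4})$.

Let $k_F(|x-y|)$ be the kernel of $F(\sqrt\Delta)$ on $\mathbb R^2$. By (21), $|k_F(r)|\le C\lambda^{1/2}r^{-3/2}$. The perpendicular segments therefore contribute
$$\int_{\partial\Omega}\int_0^{c'\delta(s)}k_F(2r)\,dr\,ds=|\partial\Omega|\int_0^\infty k_F(2r)\,dr+O(\lambda^{1/2}),$$
because $\delta^{-1/2}$ is integrable on $\partial\Omega$. Finally, Fourier inversion gives
$$\int_0^\infty k_F(2r)\,dr=\frac14\int_{\mathbb R}k_F(|r|)\,dr=\frac1{8\pi}\int_{\mathbb R}F=\frac\lambda{4\pi}.$$
This proves Theorem 3. ∎
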